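\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,latexsym}
\def\R{{\mathbb R}}
\def\OD{{\rm OD}}
\def\HOD{{\rm HOD}}
\def\HC{{\rm HC}}
\def\dom{{\rm dom}}
\def\trcl{{\rm trcl}}
\def\head#1{\par\bigskip\bigskip\noindent{\bf #1}\par\nobreak\bigskip}
\def\num#1{\par\bigskip #1}
\begin{document}

\title{Two obstructions: On the cardinals in $L(\R)$ that admit
hereditarily wellorderable invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\head{\S0 Preface}

To solve a classification problem is to inject its set of equivalence classes
into some collection of invariants. In $L(\R)$, under determinacy, such an
injection need not exist, and one would like a complete list of the reasons why
it may fail to. For the two simplest kinds of invariant, ordinals and sets of
ordinals, the list is known and has one entry.

\num{0.1. Theorem (Woodin; $AD^{L(\R)}$).} For every $A\in L(\R)$ exactly one
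of the following holds in $L(\R)$:

(I) $|A|\le|\kappa|$ for some ordinal $\kappa$;

(II) $|\R|\le |A|$.

\num{0.2. Theorem (Hjorth \cite{dich}; $AD^{L(\R)}$).} For every $A\in L(\R)$
exactly one of the following holds in $L(\R)$:

(I) $|A|\le|2^\kappa|$ for some ordinal $\kappa$;

(II) $|\R/{\mathbb Q}|\le |A|$.

\bigskip
The next kind of invariant consists of the hereditarily countable sets, which
are what the Scott analysis assigns to countable structures. Hjorth raises the
problem of an analogue of 0.1 and 0.2 at this level in \cite{orbit}, following
2.11. The purpose of this paper is to provide one.

Theorems 0.1 and 0.2 concern arbitrary sets, and so they have $\kappa$ and
$2^\kappa$ where their Borel ancestors have $\omega$ and $2^\omega$. For the
same reason $\HC=H(\omega_1)$ must be replaced by $H(\kappa)$, the collection of
sets whose transitive closure can be wellordered with size less than $\kappa$.
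For the orbit spaces of Polish groups this makes no difference, by 0.2 of
\cite{orbit}.

Two obstructions to such a classification are known. One, due to Kechris and
Louveau \cite{kl}, is the relation $E_1$ of eventual agreement on
$(2^\omega)^\omega$. The other is Hjorth's turbulence \cite{book}. Since an
arbitrary set comes with no group, we use turbulence in the form given to it by
Larson and Zapletal \cite[Chapter 3]{lz}, who call the maps $s,t$ below
{\it independent}.

\num{0.3. Definition.} A {\it Polish graph} consists of non-empty Polish spaces
$\Gamma$ and $X$ with continuous open maps $s,t:\Gamma\to X$. For
$O\subset\Gamma$, a {\it walk in $O$} from $x$ to $x'$ is a sequence
$\gamma_0,\dots,\gamma_n\in O$ with $s(\gamma_0)=x$ and $s(\gamma_n)=x'$, in
which any two consecutive terms have the same image under $s$ or the same image
under $t$. The graph is {\it turbulent} if for each non-empty open
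$O\subset\Gamma$ there is a non-empty open $V\subset X$ such that any two
non-empty open subsets of $V$ are joined by a walk in $O$.

A set $A$ is {\it turbulent} if there are a turbulent graph and a function
$h:X\to A$ such that $h\circ s=h\circ t$ and every fiber of $h$ is meager.

\bigskip
For instance, let $X$ be a turbulent Polish $G$-space, and put
$\Gamma=G\times X$, $s(g,x)=x$, $t(g,x)=g\cdot x$. The walks in an open
rectangle trace out local orbits. Thus $X/G$ is turbulent, as is any set into
which it injects.

The main result is that there is no third obstruction.

\num{0.4. Theorem ($AD^{L(\R)}$).} For every $A\in L(\R)$ exactly one of the
following holds in $L(\R)$:

(I) $|A|\le|H(\kappa)|$ for some ordinal $\kappa$;

(II) $|(2^\omega)^\omega/E_1|\le|A|$, or $A$ is turbulent.

\bigskip
Neither half of (II) can be dropped; see 6.5. Sometimes turbulence can be ruled
out in advance, leaving a dichotomy with $E_1$ alone. Kechris and Louveau proved
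such a dichotomy for increasing unions of smooth Borel equivalence relations.
From 0.4 we obtain one in which the terms of the union may have invariants of
any rank.

\num{0.5. Corollary ($AD^{L(\R)}$).} In $L(\R)$, let $E$ be the union of an
increasing sequence $(F_n)_{n\in\omega}$ of equivalence relations on a set $B$,
and suppose that each $B/F_n$ injects into some $H(\kappa)$. Then exactly one of
the following holds:

(I) $|B/E|\le|H(\kappa)|$ for some ordinal $\kappa$;

(II) $|(2^\omega)^\omega/E_1|\le|B/E|$.

\bigskip
The closest earlier results are Hjorth's dichotomies for turbulence, in
\cite[Chapter 9]{book} and \cite{turb}, which concern the orbit equivalence
relations of Polish group actions. Outside that setting, Solecki \cite{ideals}
showed that for an analytic ideal $E_1$ is the only obstruction to being
Polishable. Shani \cite{shani} proposed an extension of the turbulence dichotomy
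to all analytic equivalence relations, using a weaker notion of classification
under which $E_1$ is classifiable. Theorem 0.4 assumes no group, no algebraic
structure, and no bound on complexity. In return it says less than Hjorth's
theorems do in their own setting. The invariants are not assigned by a Borel
function, and turbulence is witnessed by a map with meager fibers, where he
obtains an embedded group action.

The plan of the proof is as follows. Given a graph on a space of generic points,
we attach to each component the sets that are definable from every one of its
vertices. This is a version of the intersection models of \cite{ksz} and
\cite{lz}. In \S2 we show that all these sets are generated by a single
hereditarily countable invariant; for the model attached to $E_1$, generation by
a set was shown in \cite{shani}. Now suppose that the components lie inside the
classes of an equivalence relation, and that the invariant fails to determine
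the class. If any two equivalent points with that invariant share some further
information, then \S3 embeds $E_1$. If not, \S4 finds turbulence. In \S5 the
invariants of many graphs are combined in an ultraproduct, as in the proofs of
0.1 and 0.2, and \S6 shows that (I) and (II) are incompatible. The background is
in \S1.

\head{\S1 Definability in $L(\R)$}

From here on we work inside $L(\R)$ and assume $AD$, so that $DC$ holds by
\cite{dc}. A {\it real} is a member of $2^\omega$. We write $\OD_{p,q}$ for
ordinal definability from the parameters $p,q$, and $\HOD_{p,q}$ for the
corresponding inner model of ZFC. Words such as ``first'' refer to the canonical
wellorder. The least transitive set having $e$ as a member is $\trcl(e)$. The
letter $d$ always denotes a bounded subset of $\omega_1$, possibly a real.

\num{1.1. Facts.} The following are standard; see \cite{ck}, and \S2 of
\cite{orbit}.

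(a) Every subset of a Polish space has the Baire property, and a wellordered
union of meager sets is meager.

(b) Every wellorderable set of reals is countable. Hence so is every
wellorderable family of open subsets of a Polish space, and $\omega_1$ is
inaccessible in every inner model of ZFC.

(c) Every set is ordinal definable from a real.

(d) A family of non-empty sets indexed by a Polish space has a choice function
on a comeager set. (For sets of reals this comes from the unfolded Banach--Mazur
game. The general case follows by (c).)

(e) There is an ordinal definable, countably complete ultrafilter $\mu$ on the
countable sets of reals such that each real belongs to $\mu$-almost every $c$.
It is the image of the Martin measure under $z\mapsto\{x:x\le_T z\}$.

(f) (Woodin.) If $w$ is a real and $B$ is an $\OD_w$ set of reals, then $B$ has
an $\infty$-Borel code in $\HOD_w$. That is, for some set of ordinals
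$S\in\HOD_w$ and some formula $\varphi$ we have
$B=\{x:L[S,x]\models\varphi(S,x)\}$.

\num{1.2. Definition.} A Polish space $X$ is {\it $d$-presented} if it has an
$\OD_d$ basis $(U_\eta)_{\eta<\lambda}$ of non-empty sets, with
$\lambda<\omega_1$. Then $X_d$ is the intersection of the $\OD_d$ dense open
subsets of $X$. By 1.1(b) it is a dense $G_\delta$. A $d$-presented space is a
{\it $d$-space} if each of its $\OD_d$ subsets is open, and therefore clopen.

\bigskip
Observe that an $\OD_d$ map between $d$-spaces is continuous and open.

\num{1.3. Lemma.} (i) If $X$ is $d$-presented then $X_d$ is a $d$-space.

(ii) If $X$ is a $d$-space and $\alpha<\omega_1$, then there is an $\OD_d$
sequence $(\sigma_\xi)_{\xi<\nu}$ of functions on $X$, with $\nu<\omega_1$, such
that for all $x\in X$
\[\HOD_{d,x}\cap V_\alpha\subset\{\sigma_\xi(x):\xi<\nu\}.\]

Proof. Let $N=\HOD_d$. Ordering $\lambda$ by inclusion of the sets $U_\eta$
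gives a notion of forcing in $N$. For $x\in X_d$ the filter
$G_x=\{\eta:x\in U_\eta\}$ is $N$-generic, and each of $x$, $G_x$ is ordinal
definable from the other and $d$.

(i) Let $B\subset X_d$ be $\OD_d$. Say $x\in B$ if and only if $\varphi(d,G_x)$,
where $\varphi$ may have ordinal parameters. Fix an infinite $\beta<\omega_1$
bounding $d$ and $\lambda$. The reals that code a triple $(\beta,d',G')$ with
$\varphi(d',G')$ form an ordinal definable set, which has an $\infty$-Borel code
in $N$. A generic collapse of $\beta$ turns $(\beta,d,G_x)$ into a real, and
such generics over $N[G_x]$ exist below every condition. So $x\in B$ if and only
if it is true in $N[G_x]$ that the collapse forces this real to satisfy the
code. When that is true it is forced by some $\eta\in G_x$, and then
$U_\eta\cap X_d\subset B$.

(ii) Here $X=X_d$. A set of ordinals in $\HOD_{d,x}$ has the form
$\{\zeta:x\in B_\zeta\}$ for some $\OD_d$ sequence $(B_\zeta)$. As each
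$B_\zeta$ is open, this set equals
$\{\zeta:\exists\eta\in G_x(U_\eta\subset B_\zeta)\}$, which is in $N[G_x]$.
Thus $\HOD_{d,x}=N[G_x]$. Since $\omega_1$ is inaccessible in $N$, some sequence
of names in $N$ of length less than $\omega_1$ covers $V_\alpha$ in every such
extension. Let $\sigma_\xi(x)$ be the value of the $\xi$th name at $G_x$. $\Box$

\bigskip
Next we recall the Vop\v enka algebra. Fix a real $w$ and a non-empty countable
set of reals $c$. Let $P_n$ be the collection of non-empty $\OD_{w,c}$ subsets
of $c^n$, ordered by inclusion. It is countable by 1.1(b), and we identify it
with its canonical copy in $\HOD_{w,c}$. Let $S_n$ be the Polish space of
$\HOD_{w,c}$-generic filters on $P_n$, with basic open sets $[C]=\{G:C\in G\}$.
Each $G\in S_n$ determines, continuously, a point $x_G\in(2^\omega)^n$, which
lies in a clopen set $U$ exactly when $U\cap c^n\in G$.

\num{1.4. Lemma (Vop\v enka).} (i) For $x\in c^n$ the filter $H_x=\{C:x\in C\}$
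is in $S_n$, and $x_{H_x}=x$.

(ii) If $B\subset(2^\omega)^n$ is $\OD_w$ and $G\in S_n$, then $x_G\in B$ if and
only if $B\cap c^n\in G$.

Proof. (i) The union of a dense set in $\HOD_{w,c}$ is all of $c^n$, since
otherwise its complement would be a condition. (ii) By 1.1(f), some $C\in G$
decides whether $x_G\in B$. Applying this to the filters $H_x$ for $x\in C$, we
see that $C\subset B$ in one case and $C\cap B=\emptyset$ in the other. $\Box$

\bigskip
The last lemma of this section is a definable form of Solecki's theorem
\cite{cover} on covering analytic sets by closed sets.

\num{1.5. Lemma.} Let $e\in\HC$ and $T=\trcl(e)$. Call a set {\it definable} if
it is ordinal definable from finitely many members of $T$. Let $X$ be a Polish
space with a basis that is definably indexed by a set of finite sequences from
$T$. Let $B\subset X$ be definable, and let ${\cal I}$ be a definable family of
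subsets of $X$ that is closed under subsets and topological closure. Then at
least one of the following holds:

(i) every point of $B$ lies in a definable member of ${\cal I}$;

(ii) there are a non-empty Polish space $\Delta$ and a continuous
$\rho:\Delta\to B$ such that $\rho[O]\notin{\cal I}$ for every non-empty open
$O\subset\Delta$.

Proof. Assume that (ii) fails. For a surjection $g:\omega\to T$, let $w(g)$ be
the real coding $\{(m,n):g(m)\in g(n)\}$. Then $g$, and so every definable set,
is $\OD_{w(g)}$.

Claim: For $w=w(g)$, the set $B$ is covered by the $\OD_w$ closed members of
${\cal I}$.

Suppose that the uncovered part $R$ is non-empty. Take an $\OD_w$ enumeration
$(U_n)_{n\in\omega}$ of the basis, and identify $x\in X$ with the real
$\{n:x\in U_n\}$. The map back from these reals to $X$ is continuous. For
$\mu$-almost every $c$ we have $R\cap c\ne\emptyset$, and then $G\mapsto x_G$
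maps $[R\cap c]\subset S_1$ continuously into $R$, by 1.4(ii). As (ii) fails,
there is a condition $C\subset R\cap c$ for which the image of $[C]$ is in
${\cal I}$. By 1.4(i), $C\in{\cal I}$. Let $F_c$ be the closure in $X$ of the
first such $C$. Closed sets are coded by reals and $\mu$ is countably complete,
so $F_c$ has a constant value almost everywhere. That value is $\OD_w$, belongs
to ${\cal I}$, and meets $R$, which is absurd. ($\Box$Claim)

Let $F^g_\xi$ be the $\xi$th $\OD_{w(g)}$ closed member of ${\cal I}$, or
$\emptyset$ if there is none. Fix $x\in B$. The surjections $g$ form a Polish
subspace of $T^\omega$. By the claim and 1.1(a), there are $\xi$ and a finite
sequence $u$ from $T$ such that $x$ belongs to
\[F=\{x':x'\in F^g_\xi\mbox{ for comeager many }g\supset u\}.\]
This set is definable. A countable dense subset of $F$ is included in $F^g_\xi$
for some single $g$. Then $F\subset F^g_\xi$, and so $F\in{\cal I}$. $\Box$

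\head{\S2 The invariants of a graph}

Throughout \S\S2--4 we fix $d$, two $d$-spaces $Z$ and $\Gamma$, and $\OD_d$
maps $s,t:\Gamma\to Z$. We think of $\gamma\in\Gamma$ as an edge from
$s(\gamma)$ to $t(\gamma)$. By adding a second copy of $\Gamma$ we may assume
that every edge has a reverse. Let $(U_\eta)_{\eta<\lambda}$ be the basis of
$Z$, and write $N_x$ for $\HOD_{d,x}$.

\num{2.1. Definition.} A {\it path} of length $k\ge 0$ is a sequence
$(x_0,\gamma_1,x_1,\dots,\gamma_k,x_k)$ with $s(\gamma_i)=x_{i-1}$ and
$t(\gamma_i)=x_i$. It {\it starts} at $x_0$ and {\it ends} at $x_k$. The paths
of each length carry the product topology. Write $x\sim y$ if there is a path
from $x$ to $y$, and put
\[K(x)=\bigcap_{y\sim x}N_y.\]
An $\OD_d$ function $\tau$ on a subset of $Z$ is {\it stable} if
$\tau(x)\in K(x)\cap\HC$ for all $x\in\dom(\tau)$.

\bigskip
The class $K(x)$ is transitive and contains $d$ and the ordinals. It contains
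any subset of $K(x)$ that is ordinal definable from finitely many members of
$K(x)$. Every member of $K(x)\cap\HC$ is the value at $x$ of a stable function.

Stable functions take values of arbitrarily high countable rank, but they divide
up the components in only countably many ways.

\num{2.2. Lemma.} There is a limit ordinal $\alpha<\omega_1$ with the following
property. For each stable $\tau$ there is a stable $\tau'$, with the same domain
and with values in $V_\alpha$, such that for all $x\sim y$ in that domain
\[\tau(x)=\tau(y)\Leftrightarrow\tau'(x)=\tau'(y).\]

Proof. Let $W_\tau$ be the set of paths, of any length $k$, for which
$\tau(x_0)$ and $\tau(x_k)$ are defined and equal. We check that $W_\tau$ is
open. For $k=0$ this says that $\dom(\tau)$ is open, as it is. For a longer path
in $W_\tau$, the set $b=\tau(x_0)$ belongs to each $N_{x_i}$. So there are
$\OD_d$ functions $\tau_i$ with $\tau_i(x_i)=b$ and $\tau_0=\tau_k=\tau$. The
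equation $\tau_{i-1}(s(\gamma))=\tau_i(t(\gamma))$ defines an $\OD_d$, hence
open, set of edges. Any path whose $i$th edge satisfies it, for each $i$, is in
$W_\tau$.

By 1.1(b) there are therefore only countably many sets $W_\tau$. For each of
them choose the first stable $\tau'$ that produces it. The rank of $\tau'(x)$ is
a locally constant function of $x$, so it takes countably many values. Let
$\alpha$ be a limit ordinal above all of these ranks. $\Box$

\num{2.3. Definition.} Let $\alpha$ be least as in 2.2, and let
$(\sigma_\xi)_{\xi<\nu}$ be the first sequence as in 1.3(ii). The
{\it invariant} of $x\in Z$ is
\[\theta(x)=\{(\eta,\xi,b): b\in K(x)\cap V_\alpha\wedge
\exists y\sim x\,(y\in U_\eta\wedge\sigma_\xi(y)=b)\}.\]

The function $\theta$ is $\OD_d$ and constant on components, and
$\theta(x)\in K(x)\cap\HC$. The third coordinates of the members of $\theta(x)$
make up exactly $K(x)\cap V_\alpha$.

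Now fix a value $a$ of $\theta$. Let $K_a$ be the set of third coordinates of
its members, and let $Y=\theta^{-1}(a)$. Until the end of \S4, {\it definable}
is meant in the sense of 1.5, with $e=(d,a)$. Since $K_a$ is closed under
pairing, a set is definable just when it is ordinal definable from $d$, $a$ and
one member of $K_a$. All these parameters belong to $K(y)$ for each $y\in Y$.
The definable sets can be wellordered, as $K_a$ is countable.

We give $Y$ the topology generated by the definable sets
\[Y_u=\{y\in Y\cap U_\eta:\sigma_\xi(y)=b\},\qquad u=(\eta,\xi,b)\in a.\]
The set $\Gamma_Y=s^{-1}[Y]$ is given the topology induced by the map
$\gamma\mapsto(\gamma,s(\gamma))\in\Gamma\times Y$.

\num{2.4. Lemma.} (i) Every definable subset of $Y$ or of $\Gamma_Y$ is clopen,
and the sets $Y_u$ form a basis for $Y$.

(ii) $Y$ and $\Gamma_Y$ are Polish, and $s,t:\Gamma_Y\to Y$ are continuous and
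open.

(iii) The component of each $y\in Y$ is a dense subset of $Y$.

Proof. (i) Suppose $B=\{y\in Y:\varphi(y,d,a,b)\}$ with $b\in K_a$, and let
$y\in B$. Choose $\xi$ with $\sigma_\xi(y)=b$. The set
$\{x\in Z:\varphi(x,d,\theta(x),\sigma_\xi(x))\}$ is $\OD_d$, so it includes
some $U_\eta$ containing $y$. Then $u=(\eta,\xi,b)$ is in $a$, and
$y\in Y_u\subset B$. For $\Gamma_Y$ argue in the same way with the set
$\{\gamma\in\Gamma:\varphi(\gamma,d,\theta(s(\gamma)),\sigma_\xi(s(\gamma)))\}$.

(ii) For $y\in Y$ let $v_y(\xi)$ be $\sigma_\xi(y)$ if that is in $K_a$, and a
new symbol $*$ otherwise. By (i), $y\mapsto(y,v_y)$ is a topological embedding
of $Y$ in $Z\times(K_a\cup\{*\})^\nu$, where $K_a\cup\{*\}$ is discrete. Every
$(y,v)$ in its range satisfies the following, with $D=\{\xi:v(\xi)\neq *\}$:

(1) $\xi\in D$ if and only if $\sigma_\xi(y)\in K(y)\cap V_\alpha$;

(2) for $\xi,\zeta\in D$, $v(\xi)=v(\zeta)$ if and only if
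$\sigma_\xi(y)=\sigma_\zeta(y)$, and likewise with $\in$ in place of $=$;

(3) for $\zeta\in D$ and all $\eta,\xi$, $(\eta,\xi,v(\zeta))\in a$ if and only
if $(\eta,\xi,\sigma_\zeta(y))\in\theta(y)$;

(4) $v[D]=K_a$.

Conversely, (1), (2) and (4) make $\sigma_\xi(y)\mapsto v(\xi)$ an
$\in$-isomorphism between the transitive sets $K(y)\cap V_\alpha$ and $K_a$. It
must be the identity, and then (3) gives $\theta(y)=a$ and $v=v_y$. The
conditions (1)--(3) are closed, because $Z$ is a $d$-space, and (4) is
$G_\delta$. So $Y$ is Polish. So is $\Gamma_Y$, which is closed in
$\Gamma\times Y$. Both spaces have bases of definable sets, so the definable
maps $s$ and $t$ are continuous and open by (i).

(iii) The component of $y$ meets every $Y_u$, since $u\in a=\theta(y)$. $\Box$

\num{2.5. Lemma.} If $y\in Y$, then every member of $K(y)$ is definable.

Proof. First let $b\in K(y)$ be a subset of $a$. Write $b=\tau(y)$ with $\tau$
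stable, and take $\tau'$ as in 2.2. Since $\tau'(y)\in K_a$, the set
\[O=\{y'\in Y\cap\dom(\tau):\tau'(y')=\tau'(y)\}\]
is definable and open. The component of $y$ meets $O$ in a dense set, on which
$\tau$ has the constant value $b$. For each $u\in a$ the set
$\{y'\in O:u\in\tau(y')\}$ is clopen. Hence $\tau(y')\cap a=b$ for all
$y'\in O$, and $b$ is definable.

The general case is by induction on rank. Let $b\in K(y)$ have only definable
members, and write $b=\tau(y)$ for an $\OD_d$ function $\tau$ on $Z$. Then
\[F=\{y'\in Y:b\subset\tau(y')\}\]
is an intersection of clopen sets, and $b=\bigcap_{y'\in F}\tau(y')$. The set
$\{u\in a:Y_u\cap F=\emptyset\}$ is ordinal definable from $d$, $a$ and $b$, so
it belongs to $K(y)$. By the first paragraph it is definable. It determines the
closed set $F$, and with it $b$. $\Box$

\num{2.6. Corollary.} Let $\psi$ be an $\OD_d$ function on $Z$ that is constant
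on components, with $\psi(x)\in N_x$ for all $x$. Then $\theta(x)=\theta(y)$
implies $\psi(x)=\psi(y)$.

Proof. For $y\in Y$ we have $\psi(y)\in K(y)$. So
$\{y'\in Y:\psi(y')=\psi(y)\}$ is definable, hence closed. It is dense by
2.4(iii). $\Box$

\head{\S3 Embedding $E_1$}

In this section all paths lie in $Y$ and carry the topology coming from $Y$ and
$\Gamma_Y$. The construction in 3.3 is of the kind introduced in \cite{kl}.

One observation will be used twice. Suppose we are given a finite tree, with its
edges directed towards the root, and a homomorphism of this tree into the graph.
If we move the images of the vertices and edges along one branch to the root by
a sufficiently small amount, keeping a path, then the rest of the tree can be
moved by a small amount so that we again have a homomorphism. To do this, work
away from the root. Once the end of an edge has moved slightly, the openness of
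$t$ supplies a nearby edge with the new end, and by the continuity of $s$ its
start has moved only slightly. We refer to this as {\it dragging}.

\num{3.1. Definition.} Let ${\cal F}$ be the set of definable functions from a
subset of $Y$ to ${\cal P}(a)$ none of whose values is definable.

For $f\in{\cal F}$, a path is {\it $f$-free} if it has an open neighbourhood $O$
with the following property. Each $\pi\in O$ starts in $\dom(f)$, and is a limit
of paths that have the same end as $\pi$ but a different value of $f$ at the
start.

\bigskip
By 2.4(i), each $f\in{\cal F}$ has clopen domain and is continuous for the
product topology on ${\cal P}(a)$. So ${\cal F}$ is countable, by 1.1(b). If
$y\in Y$, then every non-definable subset of $a$ in $N_y$ is $f(y)$ for some
$f\in{\cal F}$. The $f$-free paths form an open set, and an $f$-free path
remains so when it is prolonged beyond its end.

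\num{3.2. Lemma.} Let $f\in{\cal F}$. Every path starting in $\dom(f)$ can be
prolonged to an $f$-free path.

Proof. Let the path start at $x_0$, and put $b=f(x_0)$. Then $b\in N_{x_0}$,
while $b\notin K(x_0)$ by 2.5. So we can prolong the path to one with vertices
$x_0,\dots,x_k$ and $b\notin N_{x_k}$. Let $i$ be least with
$b\notin N_{x_{i+1}}$. Choose definable functions $g_0=f,g_1,\dots,g_i$ with
$g_j(x_j)=b$. Let $O$ be the set of paths
$(x'_0,\gamma'_1,\dots,x'_k)$ for which
\[g_0(x_0')=g_1(x'_1)=\dots=g_i(x'_i)\notin N_{x'_{i+1}},\]
all the terms being defined. This imposes a definable condition on each edge
separately, so $O$ is open. It contains our path.

Take any path in $O$, and a definable neighbourhood $Q$ of its edge
$\gamma'_{i+1}$ on which $g_i\circ s$ is defined. Suppose $g_i\circ s$ were
constant on $\{\gamma\in Q:t(\gamma)=x'_{i+1}\}$. Its value $g_i(x_i')$ is a
subset of $a$, and it would be ordinal definable from $x'_{i+1}$, $d$, $a$ and a
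member of $K_a$. It would then belong to $N_{x'_{i+1}}$, which it does not. So
we can change the value of $g_i$ at the $i$th vertex by an arbitrarily small
move of $\gamma'_{i+1}$ that fixes its end. Drag the earlier part of the path
along and keep the later part. The new path is still in $O$, so the value of $f$
at the start has changed. $\Box$

\num{3.3. Theorem.} Let $E$ be an equivalence relation on $Y$ that includes
$\sim$. Suppose that whenever $yEy'$, there is a non-definable subset of $a$ in
$N_y\cap N_{y'}$. Then $E_1$ is continuously reducible to $E$.

Proof. List ${\cal F}$ as $(f_l)_{l\in\omega}$. By hypothesis, $yEy'$ implies
that $f_l(y)=f_{l'}(y')$ for some $l,l'$.

Let $j:\omega\to\omega$ take each value infinitely often, with the first
occurrences in increasing order. We may regard $E_1$ as the relation on
$2^\omega$ that holds of $p,q$ when $\{j(n):p(n)\ne q(n)\}$ is finite. For
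$u,v\in 2^n$ write $u\equiv_i v$ if $u(r)=v(r)$ whenever $j(r)\ge i$. Let $m_n$
be the number of values that $j$ takes below $n$. Fix complete metrics on $Y$
and $\Gamma_Y$.

We construct integers $0=k_0\le k_1\le\dots$ and, for each $u\in 2^n$, a path
$\pi_u$ of length $k_{m_n}$ with an open neighbourhood $O_u$. For all
$u,v\in2^n$ we require:

(1) $O_u$ has diameter at most $2^{-n}$ in each coordinate, and every path in
the closure of $O_{u0}$ or of $O_{u1}$ has an initial segment in $O_u$;

(2) if $i\le m_n$ and $u\equiv_i v$, then $\pi_u$ and $\pi_v$ agree from vertex
$k_i$ onwards;

(3) if $l\le i<m_n$ and a path in $O_u$ starts in $\dom(f_l)$, then its initial
segment of length $k_{i+1}$ is $f_l$-free;

(4) if $l,l'\le j(n)$, and paths in $O_{u0}$ and $O_{v1}$ start at
$y\in\dom(f_l)$ and $y'\in\dom(f_{l'})$ respectively, then
$f_l(y)\ne f_{l'}(y')$.

Begin with any path of length $0$. Suppose stage $n$ is complete, and let
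$i=j(n)$. By (2) with the index $m_n$, all the $\pi_u$ have the same end. If
$i=m_n$, apply 3.2 finitely often to prolong them all by one common tail, until
each is $f_l$-free for every $l\le i$ such that it starts in $\dom(f_l)$. Let
$k_{i+1}$ be the new length. Whether or not $i=m_n$, now put provisionally
$\pi_{u0}=\pi_{u1}=\pi_u$. These paths satisfy (2).

Treat in turn the finitely many quadruples $(u,v,l,l')$ occurring in (4).
Suppose that the value of $f_l$ at the start of $\pi_{u0}$ equals the value of
$f_{l'}$ at the start of $\pi_{v1}$. The initial segment of $\pi_{u0}$ of length
$k_{i+1}$ is $f_l$-free. So we can move this segment slightly, fixing its end,
and change the first value.

It remains to restore (2). The initial segments of length $k_{i+1}$ of the paths
$\pi_z$ with $z\equiv_i u0$, glued together as (2) prescribes, form a tree whose
root is their common vertex $k_{i+1}$. We have moved one branch, and we drag the
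others along. The remaining paths are tied to these by (2) only from vertex
$k_{i+1}$ onwards, so they can stay where they are. Among them is $\pi_{v1}$,
since $u0$ and $v1$ differ at $n$. Thus the desired inequality now holds.

If the moves are small enough, they preserve the inequalities already obtained,
the freeness conditions, and membership of the initial segments in the sets
$O_u$. They also preserve membership and non-membership in the clopen sets
$\dom(f_l)$ for $l\le i$. When all the quadruples have been treated, any
sufficiently small neighbourhoods of the new paths satisfy (1), (3) and (4).

For $p\in 2^\omega$ the paths $\pi_{p|n}$ converge in each coordinate, and the
limit has an initial segment in every $O_{p|n}$. Let $\phi(p)$ be its start.
Then $\phi$ is continuous. If $p$ and $q$ differ only at places $n$ with
$j(n)<i$, then by (2) the two limit paths share vertex $k_i$, and so
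$\phi(p)\sim\phi(q)$. If there is no such $i$, then for any $l,l'$ there is $n$
with $p(n)\neq q(n)$ and $j(n)\ge l,l'$. By (4) we never have
$f_l(\phi(p))=f_{l'}(\phi(q))$, and so $\phi(p)$ and $\phi(q)$ are
$E$-inequivalent. $\Box$

\head{\S4 Finding turbulence}

We shall apply 1.5 in $Y\times Y$. For this we need a way of saying that a set
of edges fails to be turbulent which passes to its closure.

\num{4.1. Definition.} A {\it splitting} of $Y$ is a pair of disjoint open sets
with dense union. A set $F\subset Y\times Y$ is {\it small} if either

(i) one of its two projections is nowhere dense; or

(ii) for every non-empty open $V\subset Y$ there are splittings $(A_0,A_1)$ and
$(A_0',A_1')$ such that $A_0$ and $A_1$ both meet $V$, and $F$ is disjoint from
$A_0\times A'_1$ and from $A_1\times A_0'$.

\bigskip
The family of small sets is definable, and is closed under subsets and closure.

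\num{4.2. Lemma.} If $(y,y')$ lies in a definable small set $F$, then there is a
non-definable subset of $a$ in $N_y\cap N_{y'}$.

Proof. The projections of $F$ are non-empty and definable, hence open. So $F$
satisfies 4.1(ii). Declare two points of the first projection equivalent if they
are linked by a finite chain in which consecutive points are $F$-related to a
common point. Let $C$ be the class of $y$. It is also the class that includes
$F^{-1}[\{y'\}]$. Therefore
\[b=\{u\in a:Y_u\cap C=\emptyset\}\in N_y\cap N_{y'}.\]
If $b$ were definable, the closure of $C$ would be definable and hence open. So
it suffices to show that $C$ is nowhere dense.

Given $V$, take splittings as in 4.1(ii). If a definable set $B$ is disjoint
from $A_1$, then $F[B]$ is disjoint from $A_1'$. For otherwise the open set
$F[B]\cap A_1'$ includes a non-empty definable $B'$, and then
$B\cap F^{-1}[B']$ is a non-empty open set disjoint from both $A_0$ and $A_1$.
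In the same way, if a definable set $B'$ is disjoint from $A_1'$, then
$F^{-1}[B']$ is disjoint from $A_1$.

Now if $C$ meets $A_0$, it meets some $Y_u\subset A_0$. Starting from $Y_u$ and
applying these two statements alternately, we find that $C$ is disjoint from
$A_1$. So $C$ misses either $V\cap A_0$ or $V\cap A_1$. $\Box$

\num{4.3. Lemma.} Suppose $Y$ has no isolated points. Let $\Delta$ be a
non-empty Polish space and $\rho=(\rho_0,\rho_1):\Delta\to Y\times Y$ a
continuous map under which no non-empty open set has a small image. Then
$\rho_0,\rho_1$ form a turbulent graph when restricted to suitable dense
$G_\delta$ subsets of $\Delta$ and $Y$.

Proof. Choose a real $w$ such that $\Delta$ and $Y$ are $w$-presented and $\rho$
is $\OD_w$. By 4.1(i), the preimage under $\rho_i$ of a dense open set is dense.
So $\rho_0$ and $\rho_1$ map $\Delta_w$ into $Y_w$. These are $w$-spaces by 1.3,
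so the restricted maps are open.

Suppose that turbulence fails for the open set $O\subset\Delta_w$. Shrinking it,
we may assume $O=O^*\cap\Delta_w$ with $O^*$ basic. Let $V\subset Y$ be
non-empty and open. There are basic open subsets $V_0,V_1$ of $V\cap Y_w$ that
are not joined by a walk in $O$. As there are no isolated points, we may take
them disjoint. Let $B$ consist of $V_0$ and the ends of all walks in $O$ from
$V_0$, and let $B'=\rho_1[O\cap\rho_0^{-1}[B]]$. Then $B\cap V_1=\emptyset$, and
for $\gamma\in O$
\[\rho_0(\gamma)\in B\Leftrightarrow\rho_1(\gamma)\in B'.\]
Both $B$ and $B'$ are $\OD_w$, hence clopen in $Y_w$. Choose open subsets
$A_0,A_1,A_0',A_1'$ of $Y$ whose traces on $Y_w$ are $B$, $Y_w\setminus B$, $B'$
and $Y_w\setminus B'$. Since $Y_w$ is dense, these form two splittings, and they
are as in 4.1(ii) for $V$ and $\rho[O]$. Thus $\rho[O]$ is small. Its closure
includes $\rho[O^*]$, contrary to hypothesis. $\Box$

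\num{4.4. Theorem.} Let $E$ be an $\OD_d$ equivalence relation on $Z$ that
includes $\sim$. Then at least one of the following holds:

(i) for all $x,y\in Z$, $\theta(x)=\theta(y)$ implies $xEy$;

(ii) $E_1$ is continuously reducible to $E$;

(iii) $Z/E$ is turbulent.

Proof. If (i) fails, choose $a$ so that $Y=\theta^{-1}(a)$ meets more than one
$E$-class. Every class of $E|Y$ is then meager in $Y$. Indeed, a non-meager
class would be the unique class comeager in some $Y_u$, so it would be definable
and closed. By 2.4(iii) it would be all of $Y$. In particular $Y$ has no
isolated points.

Apply 1.5 to $E|Y\subset Y\times Y$ and the family of small sets. In case
1.5(i), Lemma 4.2 gives the hypothesis of 3.3, and we obtain (ii). In case
1.5(ii), Lemma 4.3 gives a turbulent graph, on a dense $G_\delta$ subset of $Y$,
whose edges join $E$-equivalent points. The map $y\mapsto[y]_E$ has meager
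fibers there, and we obtain (iii). $\Box$

\head{\S5 The ultraproduct}

\num{5.1. Theorem.} If (II) of 0.4 fails for a set $A$, then (I) holds.

Proof. We may assume $A\ne\emptyset$. By 1.1(c) there are an ordinal $\delta$
and a surjection $\Pi:\delta\times2^\omega\to A$, and $\Pi$ is $\OD_w$ for some
real $w$. For $\beta<\delta$ let $xE^\beta y$ mean that
$\Pi(\beta,x)=\Pi(\beta,y)$.

Fix $\beta$ and a non-empty countable set of reals $c$. In the notation of 1.4,
let $Z=S_1$ and $\Gamma=[E^\beta\cap c^2]\subset S_2$. For $G\in\Gamma$ put
\[s(G)=\{C\in P_1:C\times c\in G\},\qquad t(G)=\{C\in P_1:c\times C\in G\}.\]
These filters are generic. For if $D\subset P_1$ is dense and $C'\in P_2$, then
some $C\in D$ lies inside the first projection of $C'$, and
$C'\cap(C\times c)$ is a condition; the same goes for the second projection.
Also $x_G=(x_{s(G)},x_{t(G)})$, and this pair is in $E^\beta$ by 1.4(ii).

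Let $d$ be the first bounded subset of $\omega_1$ in $\HOD_{w,c}$ that codes all
of the following: the real $w$; the orders $P_1,P_2$ and their dense subsets in
$\HOD_{w,c}$; the condition $E^\beta\cap c^2$; the maps $C\mapsto C\times c$ and
$C\mapsto c\times C$; and the map $U\mapsto U\cap c$ on clopen sets. Such a $d$
exists by 1.1(b). Then $Z$ and $\Gamma$ are $d$-presented, and $s$, $t$ and
$G\mapsto x_G$ are $\OD_d$. Since $\HOD_d\subset\HOD_{w,c}$, we have $Z=Z_d$ and
$\Gamma=\Gamma_d$. So both are $d$-spaces, and \S2 supplies a function $\theta$.

Define $E$ on $Z$ by letting $G\,E\,G'$ when $x_GE^\beta x_{G'}$. This relation
is $\OD_d$ and includes $\sim$. Since $Z/E$ injects into $A$, alternatives (ii)
and (iii) of 4.4 are excluded, and 4.4(i) holds. For $x\in c$ put
$\theta_{\beta,c}(x)=\theta(H_x)$. If $x,y\in c$ and $xE^\beta y$, then
$H_{(x,y)}$ is an edge from $H_x$ to $H_y$. Hence for all $x,y\in c$
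\[xE^\beta y\Leftrightarrow\theta_{\beta,c}(x)=\theta_{\beta,c}(y).
\tag{$*$}\]
Moreover $\theta_{\beta,c}(x)\in\HC\cap\HOD_{w,c,x}$, and the construction is
uniform in $\beta$ and $c$.

Now let $c$ vary. For a function $f$ from the countable sets of reals to $\HC$,
define recursively
\[\langle f\rangle=\{\langle g\rangle: g(c)\in f(c)
\mbox{ for $\mu$-almost every }c\}.\]
The recursion is wellfounded by $DC$ and the countable completeness of $\mu$.
Call $f$ {\it good} if there is a real $x$ with $f(c)\in\HOD_{w,c,x}$ almost
everywhere. If $f$ is good, then so is each $g$ in the displayed formula.

For good $f,f'$ we have $\langle f\rangle=\langle f'\rangle$ only if $f=f'$
almost everywhere. This follows by induction on rank. If, say,
$f(c)\not\subset f'(c)$ almost everywhere, let $g(c)$ be the first member of the
difference in the wellorder of $\HOD_{w,c,x}$. Then
$\langle g\rangle\in\langle f\rangle$, and the inductive hypothesis gives
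$\langle g\rangle\notin\langle f'\rangle$.

If $f$ is good, every member of $\trcl(\langle f\rangle)$ is $\langle g\rangle$
for some $g$ with $g(c)\in\trcl(f(c))$ almost everywhere. Comparing the values
$g(c)$ in the wellorder of $\HOD_{w,c,x}$, for almost every $c$, gives a linear
order of $\trcl(\langle f\rangle)$. It is a wellorder, again by $DC$ and
countable completeness.

Put $\Theta_\beta(x)=\langle c\mapsto\theta_{\beta,c}(x)\rangle$, using the
value $\emptyset$ when $x\notin c$. Almost every $c$ contains two given reals,
so $(*)$ shows that $xE^\beta y$ if and only if
$\Theta_\beta(x)=\Theta_\beta(y)$. Finally, send $e\in A$ to
$(\beta,\Theta_\beta(x))$, where $\beta$ is least such that $e=\Pi(\beta,x)$ for
some $x$. This is well defined and injective. Its values have wellorderable
transitive closures, so by replacement they all lie in one $H(\kappa)$. $\Box$

\head{\S6 The alternatives are exclusive}

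Here we adapt the known non-classification theorems to invariants in
$H(\kappa)$.

\num{6.1. Lemma.} Let $X$ be Polish and $\psi:X\to H(\kappa)$. Then for a cone
of reals $w$, the space $X$ is $w$-presented, $\psi$ is $\OD_w$, and
$\psi(x)\in\HOD_{w,x}$ for all $x\in X_w$.

Proof. By 1.1(d), choose a wellorder of $\trcl(\psi(x))$ for each $x$ in the
intersection of a sequence of dense open sets. Take any $w$ from which this
sequence, this choice, $\psi$ and an enumerated basis are ordinal definable.
$\Box$

\num{6.2. Lemma (after Larson--Zapletal \cite{lz}).} Let $s,t:\Gamma\to X$ be a
turbulent graph, where the spaces are $w$-presented and the maps are $\OD_w$. If
$\gamma\in\Gamma_w$, then $s(\gamma),t(\gamma)\in X_w$ and
\[\HOD_{w,s(\gamma)}\cap\HOD_{w,t(\gamma)}=\HOD_w.\]

Proof. The first assertion holds because $s$ and $t$ are continuous and open. If
the second fails, a counterexample of least rank is a subset of $\HOD_w$. So
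there are $\OD_w$ functions $\tau,\tau'$ and, by 1.3(i), a non-empty open
$O\subset\Gamma$ with the following property. For all $\gamma\in O\cap\Gamma_w$
we have $\tau(s(\gamma))=\tau'(t(\gamma))$, and this set is a subset but not a
member of $\HOD_w$. Let $V$ be a basic open set given for $O$ by turbulence.

Any two non-empty open subsets of $V$ are joined by a walk in $O\cap\Gamma_w$.
Indeed, the walks in $O$ that join them, with a suitable fixed length and
pattern of coincidences, form a non-empty Polish space. On this space each
coordinate map to $\Gamma$ is continuous and open, so the Baire category theorem
applies.

Along such a walk $\tau\circ s$ is constant. For $u\in\HOD_w$ the set
$\{x\in X_w:u\in\tau(x)\}$ is clopen in $X_w$, so it must include or avoid
$V\cap X_w$. Thus $\tau(x)\cap\HOD_w$ is constant on $V\cap X_w$, and its value
is in $\HOD_w$. But some $\gamma\in O\cap\Gamma_w$ has $s(\gamma)\in V$, a
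contradiction. $\Box$

\num{6.3. Corollary.} Let $E$ be an equivalence relation on a set $B$ which is
the union of equivalence relations $F_n$, $n\in\omega$, and suppose that each
$B/F_n$ injects into some $H(\kappa)$. Then $B/E$ is not turbulent. In
particular, no subset of $H(\kappa)$ is turbulent.

Proof. Suppose a graph $s,t:\Gamma\to X$ and $h:X\to B/E$ witness turbulence. By
1.1(d) there is $h^*:X\to B$ with $h^*(x)\in h(x)$ on a comeager set. Let
$\psi_n(x)$ be the image of $[h^*(x)]_{F_n}$ under a fixed injection into some
$H(\kappa)$. Choose $w$ as in 6.1 for every $\psi_n$, and such that 6.2 applies
and $X_w$ lies inside the comeager set. Take $\gamma\in\Gamma_w$. For some $n$
we have $\psi_n(s(\gamma))=\psi_n(t(\gamma))$, and by 6.2 this value is in
$\HOD_w$. The points of $X_w$ at which $\psi_n$ takes it form a non-empty
$\OD_w$ set, which is open in $X_w$. On this non-meager set $h$ is constant, a
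contradiction. $\Box$

\num{6.4. Lemma.} There is no injection of $(2^\omega)^\omega/E_1$ into any
$H(\kappa)$.

Proof. Let $X=(2^\omega)^\omega$, and suppose $\psi:X\to H(\kappa)$ induces such
an injection. Let $\Gamma^*$ be the disjoint union of the spaces
$\Gamma^n=\{(x,y):\forall m\ge n\,(x_m=y_m)\}$, with the two projections as $s$
and $t$. Take $w$ as in 6.1, and apply \S2 with $d=w$, $Z=X_w$ and
$\Gamma=\Gamma^*_w$.

On $Z$ the relation $\sim$ is $E_1$. To see this, let $D\subset\Gamma^n$ be
$\OD_w$, dense and open. By Kuratowski--Ulam, for comeager many $x$ the section
$D_x$ is dense in $\Gamma^n_x$. The set of such $x$ is $\OD_w$, so it includes
$Z$. Hence if $x,y\in Z$ agree from $n$ onwards, then comeager many $z$ with the
same tail have both $(x,z)$ and $(y,z)$ in $\Gamma$.

By 2.6 it follows that for $x,y\in Z$ we have $xE_1y$ if and only if
$\theta(x)=\theta(y)$. By 1.1(a) and (d), there is a continuous function on a
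comeager set $C\subset Z$ that assigns to $x$ a binary relation on $\omega$
isomorphic to $(\trcl(\theta(x)),\in)$. This reduces $E_1|C$ to an orbit
equivalence relation of $S_\infty$.

But $E_1$ is continuously reducible to $E_1|C$. Identify $X$ with $2^\omega$ by
means of $j$, as in 3.3. There are a real $p_0$ and a partition of $\omega$ into
finite intervals such that $C$ contains every real agreeing with $p_0$ on
infinitely many of the intervals. Choose infinitely many intervals whose union
omits infinitely many points of each $j^{-1}(i)$. Copy $p_0$ on these, and fill
in the other places through a bijection with $\omega$ that preserves $j$.

Thus $E_1$ is Borel reducible to the orbit equivalence relation of a Polish
group action, contrary to the theorem of Kechris and Louveau \cite{kl}. $\Box$

\bigskip
Theorem 0.4 now follows from 5.1, 6.3 and 6.4. Corollary 0.5 follows from 0.4
and 6.3.

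\num{6.5. Remark.} Both halves of 0.4(II) are needed. By 6.3, the set
$(2^\omega)^\omega/E_1$ is not turbulent. On the other hand, it does not inject
into the orbit space of a turbulent action. Such an injection would lift to a
continuous reduction on a comeager set, and the end of the proof of 6.4 would
apply.

\bigskip
The graph produced in \S4 comes with no group. We do not know whether one can
always be supplied when $E_1$ is absent.

\num{6.6. Question.} Suppose that $A$ is turbulent and that
$(2^\omega)^\omega/E_1$ does not inject into $A$. Must there be a turbulent
Polish $G$-space $X$ with $|X/G|\le|A|$?

\end{document}
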